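\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Ex}[thm]{Example}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bS}{\mathbb{S}}
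\newcommand{\bE}{\mathbb{E}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}}

\begin{document}

\title[Dissipative weak solutions beyond the exponent $1+2/d$]{Dissipative weak solutions of nonlocal Euler-Korteweg and compressible Euler for all data, beyond the exponent $1+2/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the barotropic Euler system with friction and a nonlocal force has a global weak solution satisfying the energy inequality for every initial datum of finite energy on $\Td$, $d\ge2$. The result applies to the three-dimensional nonlocal Euler-Korteweg system with a logarithmic potential. It also applies to the isentropic Euler equations with $1\le\gamma<(3+\sqrt5)/2$ in two dimensions and $1\le\gamma<(4+\sqrt7)/3$ in three. These ranges go beyond $\gamma=1+2/d$, above which averaging subsolutions costs energy. We overcome this loss of convexity by changing the weights of the average in time. This allows us to follow an arbitrarily rough approximate solution while keeping a reserve of energy.
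\end{abstract}

\maketitle

\section{Introduction}

We study the barotropic Euler system with friction and an interaction force
\begin{align}
&\p_t\rho+\DIV m=0, &&\text{in }(0,\infty)\times\Td,\label{eq:1}\\
&\p_t m+\DIV\frac{m\otimes m}{\rho}+\nabla p(\rho)=-\alpha m-\rho\,\nabla W*\rho, &&\text{in }(0,\infty)\times\Td,\label{eq:2}
\end{align}
where $\Td=\R^d/\Z^d$ and $d\ge2$. Here $\rho$ is the density, $m$ the momentum, $p$ the pressure, $\alpha\ge0$ the friction coefficient and $W$ an even kernel. For $\alpha=0$, $W=0$ and $p=\rho^\gamma$ these are the isentropic Euler equations. Another example is
\begin{equation}\label{eq:EK}
p(\rho)=\rho F'(\rho)-F(\rho)+\frac{\rho^2}{2\eta^2},\qquad W=-\frac{\omega_\eta}{\eta^2},\qquad \alpha=\frac1\varepsilon,
\end{equation}
where $\omega_\eta$ is a smooth radial mollifier at scale $\eta$. Up to a rescaling of time, this is the nonlocal Euler-Korteweg system from which Elbar, Gwiazda, Skrzeczkowski and \'Swierczewska-Gwiazda \cite{EGSS} derived the degenerate Cahn-Hilliard equation.

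Our starting point is a difficulty raised in \cite{EGSS}. The relative entropy argument of Lattanzio and Tzavaras \cite{LT} requires weak solutions that satisfy the energy inequality. Their global existence was unknown, and for this reason \cite{EGSS} works with measure-valued solutions. We construct such weak solutions for all data of finite energy, with vacuum and without any smallness or symmetry.

Convex integration, introduced for fluids by De Lellis and Sz\'ekelyhidi \cite{DLS1,DLS2}, gives global weak solutions for general data when the energy inequality is not imposed \cite{Wie,DFM,AF}. With the inequality, Sz\'ekelyhidi and Wiedemann \cite{SW} obtained a dense set of data for the incompressible equations. Chen, Vasseur and Yu \cite{CVY} did the same for the isentropic equations with $1<\gamma\le1+2/d$, and Boutros and Markfelder \cite{BM} reached a dense set under the local energy inequality. Very recently, existence for every datum was proved in the incompressible case \cite{Inc}.

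The exponent $1+2/d$ is a structural barrier. Let $p=\rho^\gamma$. A density fluctuation with internal energy $e$ exerts the stress $(\gamma-1)e\,I$. Convex integration reproduces this stress by velocity oscillations with kinetic energy $Ke$, where
\[
K=\tfrac d2(\gamma-1).
\]
If $K\le1$, subsolutions can be averaged, mollified and passed to weak limits at no cost in energy, as in the incompressible case. If $K>1$, each of these operations can violate the energy inequality, and we do not know of a stability estimate that could replace them. The system \eqref{eq:EK} contains a quadratic pressure, so in three dimensions it lies on the wrong side of the barrier. The contribution of this paper is a method that works for $K>1$.

Let us describe it for $\alpha=0$, $W=0$. Take approximate solutions $U^k$ with energy at most $E_0+o(1)$, where $E_0$ is the initial energy. If they converge strongly, we are done. Otherwise they store energy in oscillations at times $s_j$ decreasing to some $t_0$. Damping these oscillations frees energy, and any positive amount suffices for convex integration afterwards. But energy is needed immediately after $t_0$, and damping at time $s_{j+1}$ may destroy the oscillations at time $s_j$. So we have to free energy and still keep following $U^k$.

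We do this with an average $(1-c)U^k+cU'$, where $c$ is small and $U'$ is an approximate solution with energy $E_0-G$. The average saves the energy $cG$ and costs about $c(K-1)\cV$, where $\cV$ measures the distance between $U^k$ and $U'$. Whenever $\cV$ exceeds $G$ by a fixed factor, we move $U'$ towards $U^k$ and increase $c$ \emph{so that the average does not change}. By convexity of the energy, this multiplies $G$ by a fixed factor larger than one. Since $G\le E_0$, it happens a bounded number of times, however irregular $U^k$ is. Hence $c$ stays small. The saving exceeds the cost as long as, roughly, $K<2$. This is Proposition~\ref{prop:track}. A second ingredient, Proposition~\ref{prop:glue}, connects two approximate solutions that have the same weak limit but different oscillations.

We also use three known devices. Restarting a measure-valued solution to discard its defect is used in \cite{BFH,FJL}. Mollifying it to obtain a smooth subsolution comes from \cite{SW,CVY}. The final convex integration is of Nash type \cite{Nash,DLS3}.

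\subsection{Precise statement of the main result}
Let $P\in C([0,\infty))$ satisfy $P''(\rho)=p'(\rho)/\rho$. The energy of $U=(\rho,m)$ is $\cE(U)=\cC(U)+\cI(\rho)$, where
\[
\cK(U)=\int_{\Td}\frac{|m|^2}{2\rho},\qquad \cC(U)=\cK(U)+\int_{\Td}P(\rho),\qquad \cI(\rho)=\frac12\int_{\Td}\rho\,W*\rho .
\]
As usual, $|m|^2/\rho$ is $0$ if $\rho=|m|=0$ and $+\infty$ if $\rho=0<|m|$. For a function or functional $f$ we denote its Jensen gap by
\[
J_cf(a,b)=(1-c)f(a)+cf(b)-f\big((1-c)a+cb\big).
\]

\begin{Ass}[pressure and kernel]\label{ass}
The pressure $p\in C^1([0,\infty))\cap C^2((0,\infty))$ is convex, $p(0)=0$, and $p'>0$ on $(0,\infty)$. Moreover:
\begin{enumerate}
\item There are $\beta,\theta\in(0,1)$ and $A\ge1$ such that, with $Q(a,b)=\beta^{-1}J_\beta P(b,a)$,
\begin{equation}\label{eq:H}
J_c\big(\tfrac d2p-P\big)(a,b)\le\theta c\,Q(a,b),\qquad J_cp(a,b)\le Ac\,Q(a,b)
\end{equation}
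for all $a,b\ge0$ and $c\in[0,1]$.
\item The kernel $W\in C^2(\Td)$ is even. If $W\neq0$, then $p'(0)>0$.
\end{enumerate}
\end{Ass}

\begin{Ex}\label{ex}
The following pressures satisfy the assumption, see Appendix~\ref{app:ineq}.
\begin{enumerate}
\item $p=a_0\rho+a_1\rho^\gamma$ with $a_0,a_1\ge0$ not both zero (and $a_0>0$ if $W\ne0$), where $1<\gamma<\gamma_d$ and
\[
\gamma_2=\tfrac{3+\sqrt5}{2}\approx2.618,\qquad\gamma_3=\tfrac{4+\sqrt7}{3}\approx2.215,\qquad\gamma_d=\tfrac{d}{d-2}\ \ (d\ge4).
\]
\item The pressure \eqref{eq:EK} for $d\in\{2,3\}$ and $F=a_0\rho\log\rho+F_0$. Here $a_0>0$, $F_0\in C^3([0,\infty))$, $F_0(0)=0$, and
\[
7\eta^2\sup_{\rho\ge0}\big(|F_0''(\rho)|+\rho|F_0'''(\rho)|\big)<1 .
\]
No convexity of $F$ is required.
\end{enumerate}
\end{Ex}

\begin{Def}
A dissipative weak solution with datum $U^0$ is a weakly continuous map $U=(\rho,m):[0,\infty)\to L^1(\Td)$ with $\rho\ge0$ and $U(0)=U^0$, which solves \eqref{eq:1}--\eqref{eq:2} in distributions and satisfies
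\begin{equation}\label{eq:EI}
\cE(U(t))+2\alpha\int_0^t\cK(U)\le\cE(U^0)\qquad\text{for every }t\ge0 .
\end{equation}
\end{Def}

\begin{thm}\label{thm:main}
Let $d\ge2$, $\alpha\ge0$, and let Assumption~\ref{ass} hold. For every $U^0=(\rho^0,m^0)\in L^1(\Td)$ with $\rho^0\ge0$ and finite energy, the system \eqref{eq:1}--\eqref{eq:2} has a global dissipative weak solution. If $\alpha=0$, it can be chosen so that $\cE(U(t))=\cE(U^0)$ for a.e.\ $t$.
\end{thm}

In particular, such solutions exist for the isentropic Euler equations with $1\le\gamma<\gamma_d$. They also exist for the nonlocal Euler-Korteweg system of Example~\ref{ex}(2), for every $\varepsilon>0$.

The theorem has limitations. It does not reach $\gamma\ge\gamma_d$, the quartic double-well potential, or the local Euler-Korteweg system. When $W\neq0$ it needs the term $a_0\rho\log\rho$, which is absent from the smooth potentials of \cite{EGSS}. We claim neither uniqueness nor a local energy inequality. A weaker statement for more general pressures is given in Remark~\ref{rem:eps}.

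\section{Physical background of the system}

\noindent\underline{The nonlocal Euler-Korteweg system.} In \eqref{eq:EK} the capillary energy is $\frac1{4\eta^2}\iint\omega_\eta(y)|\rho(x)-\rho(x-y)|^2$. Expanding the square splits it into a repulsive quadratic pressure and a smooth attraction. The term $a_0\rho\log\rho$ is the free energy of an ideal gas, so $p'(0)>0$ says that the dilute vapor is ideal. A concave $F_0$, such as $F_0=-\rho^2$, produces a spinodal region and phase separation.

\medskip
\noindent\underline{The exponent $1+2/d$.} This is the adiabatic exponent of a monatomic gas, whose pressure comes entirely from the motion of its particles. A stiffer fluid exerts more pressure per unit of energy than any isotropic motion does. This is why its pressure defect cannot be converted into velocity oscillations for free. Sharp bounds for such defects are discussed in \cite{ELW}.

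\section{Subsolutions and their averages}\label{sec:sub}

In Sections~\ref{sec:sub} and~\ref{sec:approx} we allow any $\alpha\in\R$, because we shall reverse time. All time intervals have length at most $1$. Constants $C$ may depend on $d$, $p$, $W$, $\alpha$, the mass and, unless we say otherwise, on a bound for the energies and stresses involved.

\subsection{States and paths}
Let $M=\int\rho^0>0$, the case $M=0$ being trivial. If $\ddot\xi=-\alpha\dot\xi$, the change of frame
\begin{equation}\label{eq:frame}
U\mapsto U_\xi=(\rho,\,m+\dot\xi\rho)(t,x-\xi(t))
\end{equation}
preserves \eqref{eq:1}--\eqref{eq:2} and the energy balance. We may therefore assume $\int m^0=0$. A \emph{state} is a pair $U=(\rho,m)\in L^1$ of finite energy with $\rho\ge0$, $\int\rho=M$ and $\int m=0$. We add a constant to $P$ so that $\cE\ge\cK$ for all states. We write
\[
\bS(U)=\frac{m\otimes m}{\rho}+p(\rho)I,\qquad\|U\|_w=\|U\|_{H^{-d-2}},\qquad\|f\|_*=\|W*f\|_{C^1}.
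\]
The map $\bS$ is convex in the sense of quadratic forms.

Letting $b\to a$ and then $c\to0$ in \eqref{eq:H} gives
\begin{equation}\label{eq:A}
0\le p''\le AP''.
\end{equation}
Hence $p(\rho)$ and $|P(2\rho)|$ are bounded by $C(1+\rho+|P(\rho)|)$. Also, $P$ is strictly convex and superlinear. So sets of states with bounded energy are weakly compact in $L^1$, and $\|\cdot\|_w$ metrizes their weak topology. On such sets $\cK$ and $\int P$ are lower semicontinuous, while $\cI$ and $\|\cdot\|_*$ are continuous.

We say that $U_n\to U$ \emph{strongly} if $U_n\rightharpoonup U$ and $\cE(U_n)\to\cE(U)$. By strict convexity, this is equivalent to the convergence of $\rho_n$ and $P(\rho_n)$ in $L^1$ and of $m_n/\sqrt{\rho_n}$ in $L^2$. It implies $\bS(U_n)\to\bS(U)$ in $L^1$. By Vitali's theorem it is preserved under convex combinations.

\begin{Def}
A \emph{subsolution} on $[a,b]$ is a weakly continuous curve of states $U$ with bounded energy, together with a positive semidefinite matrix-valued measure $R\in L^\infty(a,b;\mathcal M(\Td))$, such that \eqref{eq:1} holds and
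\begin{equation}\label{eq:sub}
\p_tm+\DIV(\bS(U)+R)=-\alpha m-\rho\nabla W*\rho .
\end{equation}
It is a \emph{path} if $U$ is strongly continuous. We set
\[
r=\tfrac12\tr R(\Td),\quad \Phi=\cK(U)+r,\quad L=\cE(U)+r,\quad z(t)=2\alpha\int_a^t\Phi,\quad\Lambda=L+z,
\]
and call $L$ the \emph{load}.
\end{Def}

After convex integration, $\Phi$ will be the kinetic energy, $L$ the total energy and $z$ the energy lost to friction. Inequalities involving $r$ are meant for a.e.\ $t$. Decorations are inherited: $L'$ is the load of $U'$, and so on. Paths with matching endpoints can be concatenated. A subsolution is Lipschitz for $\|\cdot\|_w$, with a constant depending only on its load. The reversal $(\rho,-m,R)(-t)$ preserves the load and replaces $\alpha$ by $-\alpha$.

\subsection{Averages}
On the torus, a small force is the divergence of a small \emph{positive} stress.

\begin{lem}\label{lem:rod}
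For each $f\in L^1(\Td;\R^d)$ with zero mean there is a positive semidefinite field $\cA(f)$ with $\DIV\cA(f)=f$ and $\int\tr\cA(f)\le C(d)\|f\|_1$. If $f$ is measurable or continuous in $(t,x)$, so is $\cA(f)$.
\end{lem}

\begin{proof}
For $y\in\R^d$ let $T_y=y\otimes y\int_0^1\delta_{sy}\,ds$, a measure on $\Td$. Then $\DIV T_y=y(\delta_0-\delta_y)$. The function $B(y)=\prod_i(1-|y_i|)_+$ satisfies $\sum_{n\in\Z^d}(y+n)B(y+n-e)=e$ for all $y,e\in\R^d$. Hence $H_e=\int_{\R^d}B(y-e)T_y\,dy\ge0$ satisfies $\DIV H_e=e(\delta_0-1)$. Take $\cA(f)=\sum_i(H_{e_i}*f_i^++H_{-e_i}*f_i^-)$.
\end{proof}

Let $\bE$ denote an average over a family of subsolutions. Then $\bar U=\bE U$ solves \eqref{eq:sub} with the positive stress
\begin{equation}\label{eq:avg}
\bar R=\bE R+\bE\,\bS(U)-\bS(\bar U)+\cA\big(\bE[\rho\nabla W*\rho]-\bar\rho\nabla W*\bar\rho\big).
\end{equation}
The argument of $\cA$ has zero mean because $W$ is even. For two states we define
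\[
\cV(U,U')=\beta^{-1}J_\beta\cC(U',U)\ge\int Q(\rho,\rho'),\qquad\cN(U,U')=\|\rho'-\rho\|_1\|\rho'-\rho\|_* .
\]
Since $\cI$ is quadratic,
\begin{equation}\label{eq:Emix}
\cE\big((1-c)U+cU'\big)=(1-c)\cE(U)+c\,\cE(U')-J_c\cC(U,U')-c(1-c)\cI(\rho'-\rho),
\end{equation}
and $|\cI(\rho'-\rho)|\le\cN$.

\begin{lem}[mixing]\label{lem:mix}
If $U,U'$ are paths and $c\in[0,1]$, then $\bar U=(1-c)U+cU'$ is a path with
\begin{align}
\bar L&\le(1-c)L+cL'+c\,(\theta\cV+C\cN),\label{eq:mixL}\\
\bar\Phi&\le(1-c)\Phi+c\Phi'+Cc\,(\cV+\cN).\label{eq:mixPhi}
\end{align}
In particular, $\bar L\le L+Cc$.
\end{lem}

\begin{proof}
The argument of $\cA$ in \eqref{eq:avg} is $c(1-c)(\rho'-\rho)\nabla W*(\rho'-\rho)$. Therefore
\[
\bar r\le(1-c)r+cr'+J_c\cK(U,U')+\tfrac d2\int J_cp(\rho,\rho')+Cc\,\cN .
\]
Add \eqref{eq:Emix}, respectively $\cK(\bar U)$, and use \eqref{eq:H}.
\end{proof}

Next we average over frames. Let $U$ be a subsolution on $[a,b]$ and $\sigma\in(0,1]$. Put $\ell(t)=\sigma\int_a^te^{-\alpha(s-a)}ds$, and let $Y$ be a standard Gaussian vector with density $\Gamma$. The \emph{spreading} of $U$ with speed $\sigma$ is the average of \eqref{eq:frame} over $\xi=\ell(t)Y$:
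\begin{equation}\label{eq:spread}
U^\sigma=\big(\Gamma_\ell*\rho,\ \Gamma_\ell*m+\dot\ell\,(y\Gamma)_\ell*\rho\big),\qquad\text{where }f_\ell=\ell^{-d}f(\cdot/\ell).
\end{equation}

\begin{lem}[spreading]\label{lem:spread}
If $U$ is strongly continuous at $t=a$, then $U^\sigma$ is a path starting from $U(a)$. There is $N(t)\ge0$ such that
\[
|\cE(U)-\cE(U^\sigma)-N|\le C\sigma,\quad|\cK(U)-\cK(U^\sigma)|\le N+C\sigma,\quad r^\sigma\le r+C(N+\sigma),
\]
where $C$ does not depend on the energy.
\end{lem}

\begin{proof}
Let $N=\bE\,\cC(U_\xi)-\cC(U^\sigma)$, which is the sum of a kinetic and a potential Jensen gap. We have $\bE\cK(U_\xi)=\cK(U)+O(\sigma^2)$, and $\int P(\rho)$ is translation invariant. Since $W\in C^2$, both $\cI(\rho^\sigma)-\cI(\rho)$ and the $L^1$ norm of the argument of $\cA$ in \eqref{eq:avg} are $O(\sigma)$. By \eqref{eq:A}, the Jensen gap of $p$ is at most $A$ times that of $P$. This gives the three estimates.

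For $t>a$ the functions \eqref{eq:spread} are continuous in $(t,x)$ and $\rho^\sigma>0$. As $t\to a$, Jensen's inequality shows that $\Gamma_\ell*U(t)\to U(a)$ strongly. The remaining term $n=(y\Gamma)_\ell*\rho$ tends to $0$ in $L^1$, and $|n|^2/\rho^\sigma\le(|y|^2\Gamma)_\ell*\rho\to d\,\rho(a)$ in $L^1$. Hence $\int|n|^2/\rho^\sigma\to0$ by Vitali's theorem.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

We begin with the usual construction of measure-valued solutions.

\begin{lem}\label{lem:mv}
For every state $V$ there are a subsolution on $[0,1]$ with $U(0)=V$ and a bounded function $D\ge0$ such that $r\le\frac d2AD$ and
\begin{equation}\label{eq:mv}
\cE(U(t))+D(t)+2\alpha\int_0^t\cK(U)\le\cE(V)+2|\alpha|\int_0^tD .
\end{equation}
In particular, $U$ is strongly continuous at $t=0$.
\end{lem}

\begin{proof}
We use a Galerkin scheme like the one in \cite[Section 4.2]{EGSS}. Let $(\rho_n^0,m_n^0)=\Gamma_{1/n}*V$, and let $X_n$ be the space of trigonometric vector fields of degree at most $n$. We look for $u_n(t)\in X_n$ such that $U_n=(\rho_n,\rho_nu_n)$ solves \eqref{eq:1} with $\rho_n(0)=\rho_n^0$, and solves \eqref{eq:2}, with the additional force $-u_n/n$, when tested against $X_n$. The initial value $u_n(0)$ is the $L^2(\rho^0_n\,dx)$-projection of $m_n^0/\rho_n^0$. A local solution exists by the contraction principle. Testing with $u_n$ gives
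\[
\cE(U_n(t))+\int_0^t\Big(2\alpha\cK(U_n)+\tfrac1n\|u_n\|_2^2\Big)=\cE(U_n(0))\le\cE(V)+o(1).
\]
By Gronwall's lemma, the energy and $\frac1n\int\|u_n\|_2^2$ are bounded. For fixed $n$ this keeps $\rho_n$ smooth and away from zero, so the solution exists on $[0,1]$.

Along a subsequence, $U_n\to U$ weakly in $L^1$, uniformly in time. Also $\bS(U_n)$, $\cK(U_n)$ and $\cC(U_n)$ have weak-$*$ limits $\overline\bS$, $\overline\cK$ and $\overline\cC$. Put $R=\overline\bS-\bS(U)$ and $D=\overline\cC-\cC(U)$. By convexity, $R\ge0$ and $0\le\overline\cK-\cK(U)\le D$. The convexity of $AP-p$ gives $r\le\frac d2AD$. The nonlocal terms converge because $W*\rho_n\to W*\rho$ in $C^1$, and the additional force tends to zero in $L^2$. We obtain \eqref{eq:sub} and \eqref{eq:mv}. The last assertion follows from \eqref{eq:mv} and lower semicontinuity.
\end{proof}

\begin{proposition}\label{prop:approx}
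For every state $V$ and $\eps>0$ there is a path on $[0,1]$ starting from $V$ with $r\le\eps$ and $\Lambda\le\cE(V)+\eps$.
\end{proposition}

\begin{proof}
Take $U$ from Lemma~\ref{lem:mv} and spread it with a small speed $\sigma$. The function
\[
e(t)=\cE(V)-\cE(U^\sigma(t))-2\alpha\int_0^t\cK(U^\sigma)
\]
is continuous and $e(0)=0$. By \eqref{eq:mv} and Lemma~\ref{lem:spread},
\[
D+N\le e+C\sigma+2|\alpha|\int_0^t(D+N).
\]
As long as $e\le\sigma$, Gronwall's lemma gives $D+N\le C\sigma$. Hence $r^\sigma\le C\sigma$ and $e\ge-C\sigma$, with $C$ independent of the energy. At the first time when $e=\sigma$ we start the construction again from the current state. After $n$ restarts the concatenated path satisfies
\[
\cE+2\alpha\int_0^t\cK\le\cE(V)-n\sigma+C\sigma .
\]
Since $0\le\cK\le\cE$, this bounds the energy, and then $n$. So we reach $t=1$ after finitely many restarts. It remains to take $\sigma$ small.
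\end{proof}

\begin{lem}[bridge]\label{lem:bridge}
Let $h\in(0,1]$ and $E>0$. Any two states with energy at most $E$ are joined by a path on $[0,h]$ with load at most $C(h,E)$.
\end{lem}

\begin{proof}
On $[0,h/3]$ take a path from the first state and spread it with speed $1$. On $[2h/3,h]$ do the same backwards in time from the second state. By \eqref{eq:spread}, it remains to join two states $(\rho_i,m_i)$, $i=1,2$, with uniform $C^3$ bounds and a uniform positive lower bound for the densities.

Starting from the first, let $m=\phi(t)m_1$, where $\phi$ decreases smoothly from $1$ to $0$, and define $\rho$ by \eqref{eq:1}. Do this so quickly that the density keeps half of its lower bound. Treat the second state in the same way, backwards in time. We arrive at states $(\rho_1',0)$ and $(\rho_2',0)$. Join them with $m=\psi(t)\nabla\Delta^{-1}(\rho_1'-\rho_2')$, where $\psi\ge0$ is a bump function with integral $1$. The resulting error in \eqref{eq:2} is bounded and has zero mean, so Lemma~\ref{lem:rod} provides the stress.
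\end{proof}

\section{Tracking and gluing approximate solutions}

\subsection{Following a path with a reserve of energy}
The next result is the core of the proof. None of its constants depends on the regularity of $U$.

\begin{proposition}[tracking]\label{prop:track}
Let $\alpha\ge0$ and $E^*>0$. There are $\tau,\mu,\kappa\in(0,1)$, and for each $G_0>0$ a constant $C_0(G_0)\ge1$, with the following property. Let $U$ be a path on $[s,\tau]$, $s\ge0$, with $\Lambda\le E\le E^*$. Let $V'$ be a state with
\[
\cE(V')<E-G_0,\qquad\|\rho_{V'}-\rho(s)\|_*\le\tfrac\mu2\sqrt{G_0},
\]
and let $0<c_0\le1/C_0$. Then there is a path $\bar U$ on $[s,\tau]$ starting from $(1-c_0)U(s)+c_0V'$ such that
\[
\bar\Lambda\le E-\kappa c_0G_0,\qquad\bar z\le z+C_0c_0 .
\]
Moreover, for every $t$ we have $\bar U(t)=(1-c)U(t)+cU'$ for some $c\le C_0c_0$ and some state $U'$ with $\cE(U')\le E^*$.
\end{proposition}

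\begin{proof}
Fix $\lambda\in(1,1/\theta)$ and put $\kappa=(1-\theta\lambda)/2$, $\kappa'=\beta(\lambda-1)/2$. We construct, piecewise in time, a weight $c$, a number $G$, a path $U'$ and a function $z'\ge0$. Their initial values are $c_0$, $G_0$, $V'$ and $0$, and they will satisfy
\begin{equation}\label{eq:inv}
\cE(U')+z'<E-G,\qquad\|\rho'-\rho\|_*\le\big(\tfrac\mu2+C_1(t-s)\big)\sqrt G .
\end{equation}
The constant $C_1$ is fixed in Step 1 and does not depend on $\mu$. We take $\tau\le\mu/(2C_1)$. Write $\cV=\cV(U,U')$. By \eqref{eq:inv} and Lemma~\ref{lem:L1},
\begin{equation}\label{eq:N}
\cN\le C\mu\sqrt{G\cV}.
\end{equation}
If $W=0$, both \eqref{eq:N} and the second part of \eqref{eq:inv} are trivial.

\step{Step 1: Evolution when $\cV<\lambda G$.} We keep $c$ and $G$ fixed, continue $U'$ by Proposition~\ref{prop:approx}, and let $\dot z'=2\alpha\Phi'$. We choose the tolerance so small that $L'+z'$ stays below $E-G$ by a positive margin. The function $\cV$ is continuous in time, and we stop when it reaches $\lambda G$. Until then, \eqref{eq:1} and Lemma~\ref{lem:L1} give
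\[
\frac{d}{dt}\|\rho'-\rho\|_*\le C\|W\|_{C^2}\|m'-m\|_1\le C_1\sqrt G .
\]
So \eqref{eq:inv} is preserved.

\step{Step 2: Exchange when $\cV\ge\lambda G$.} Without advancing time, we replace $(U',z',c,G)$ by
\[
U''=(1-\beta)U'+\beta U,\quad z''=(1-\beta)z'+\beta z,\quad c''=\frac{c}{1-\beta},\quad G''=(1+\kappa')G .
\]
Then $c''(U''-U)=c(U'-U)$. Hence neither $(1-c)U+cU'$ nor $(1-c)z+cz'$ changes. By \eqref{eq:Emix}, \eqref{eq:N} and $G\le\cV$,
\begin{align*}
\cE(U'')+z''&<(1-\beta)(E-G)+\beta E-\beta(1-C\mu)\cV\\
&\le E-\big(1-\beta+\beta\lambda(1-C\mu)\big)G\le E-G''
\end{align*}
if $\mu$ is small. Also $\|\rho''-\rho\|_*\le\|\rho'-\rho\|_*$. So \eqref{eq:inv} is preserved.

\step{Step 3: Conclusion.} By \eqref{eq:inv} we always have $G<E^*$. Therefore the number of exchanges is at most $n_0=\log(E^*/G_0)/\log(1+\kappa')$. The construction thus reaches $t=\tau$, and $c\le(1-\beta)^{-n_0}c_0\le1$ if $C_0\ge(1-\beta)^{-n_0}$.

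By Lemma~\ref{lem:mix}, $\bar U=(1-c)U+cU'$ is a path. Between exchanges we have $\cV\le\lambda G$ and $\cN\le C\mu G$. The product $cG$ is nondecreasing, so \eqref{eq:mixPhi} gives
\[
\bar z\le(1-c)z+cz'+C\tau cG .
\]
This implies the bound on $\bar z$, after increasing $C_0$. Adding \eqref{eq:mixL}, we get
\[
\bar\Lambda\le(1-c)E+c(E-G)+(\theta\lambda+C\mu+C\tau)\,cG\le E-\kappa c_0G_0
\]
for $\mu$ and $\tau$ small.
\end{proof}

\subsection{Removing and creating oscillations}
Let $U$ be a weakly continuous curve of states with bounded energy. We call a time $s$ \emph{regular} for $U$ if $\cE(U(t))\to\cE(U(s))$ along some sequence $t\uparrow s$ and along some sequence $t\downarrow s$. Lebesgue points of $\cE(U(\cdot))$ are regular, so almost every time is regular. In this subsection $\alpha\in\R$.

\begin{proposition}[release]\label{prop:release}
Let $U^k$ be paths on $[a,s]$ with $L^k\le B$, converging to $U$ uniformly in $\|\cdot\|_w$. Assume that $\cE(U(t))\to\cE(U(s))$ along a sequence $t\uparrow s$. Let $w\in(0,1]$ and $\eps>0$. For all large $k$ there is a path on $[a,s]$ with load at most $B+\eps$ that goes from $U^k(a)$ to $(1-w)U^k(s)+wV^k$, where the state $V^k$ satisfies
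\[
\|V^k-U(s)\|_w\le\eps,\qquad\cE(V^k)\le\cE(U(s))+\eps .
\]
\end{proposition}

\begin{proof}
Put $V=U(s)$, so that $\cE(V)\le B$. Fix a large integer $n$ and let $\chi=w/n$. For small $h$ choose times $s-h<a_0<\dots<a_n<s$ with $\cE(U(a_i))\le\cE(V)+h$. We write $o(1)$ for quantities that vanish, uniformly in time, when first $k\to\infty$ and then $h\to0$.

\step{Step 1: Construction.} Let $S_i$ be the spreading of $U^k|_{[a_{i-1},a_i]}$ with speed $h$. Its load is at most $C$. As $k\to\infty$, the state $S_i(a_i)$ converges uniformly to the expression \eqref{eq:spread} formed from $U(a_i)$, which has a positive density. By Jensen's inequality,
\begin{equation}\label{eq:Si}
\cE(S_i(a_i))\le\cE(V)+o(1).
\end{equation}
Put $V_1=S_1(a_1)$. Given $V_i$, let $U_i'$ be the path of Proposition~\ref{prop:approx} that starts from $V_i$ at time $a_i$, with tolerance $h$. For $i<n$ set
\[
V_{i+1}=\tfrac{i}{i+1}U'_i(a_{i+1})+\tfrac1{i+1}S_{i+1}(a_{i+1}).
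\]
Our path equals $U^k$ on $[a,a_0]$, equals
\begin{equation}\label{eq:three}
\big(1-(i+1)\chi\big)U^k+i\chi\,U_i'+\chi\,S_{i+1}\qquad\text{on }[a_i,a_{i+1}],\quad0\le i<n,
\end{equation}
and equals $(1-w)U^k+wU'_n$ on $[a_n,s]$. For $i=0$ the middle term is absent. The pieces match at the times $a_i$. We put $V^k=U_n'(s)$.

\step{Step 2: The load.} Paths with bounded load are uniformly Lipschitz for $\|\cdot\|_w$. So all states above, at times in $[a_0,s]$, lie within $o(1)$ of $V$ in this norm. For these states $\cI=\cI(\rho_V)+o(1)$ and $\cN=o(1)$. By lower semicontinuity, they and their convex combinations have energy at least $\cE(V)-o(1)$. By \eqref{eq:Si}, the convexity of $\cC$ and induction on $i$,
\[
L_i'\le\cE(V)+o(1).
\]
This gives the claims on $V^k$. It also gives, by the definition of $\cV$,
\[
\cV(U^k,U'_i)\le\beta^{-1}\big[(1-\beta)\cE(V)+\beta B-\cE(V)\big]+o(1)=B-\cE(V)+o(1).
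\]
By \eqref{eq:mixL}, for every $c\in[0,1]$ the load of $(1-c)U^k+cU_i'$ is at most
\[
(1-c)B+c\,\cE(V)+c\theta\big(B-\cE(V)\big)+o(1)\le B+o(1).
\]
The path \eqref{eq:three} is a mixture of such a path, with weight $1-\chi$, and of $S_{i+1}$, with weight $\chi$. So its load is at most $B+C/n+o(1)$. We choose $n$, then $h$, then $k$.
\end{proof}

\begin{proposition}[gluing]\label{prop:glue}
Let $U^k$ be paths on $[s-h,s+h]$ with $L^k\le B$, converging uniformly in $\|\cdot\|_w$ to a curve $U$ for which $s$ is regular. Let $\eps>0$. For all large $k$ and $k'$ there is a path on $[s-h,s+h]$ from $U^k(s-h)$ to $U^{k'}(s+h)$ with load at most $B+\eps$.
\end{proposition}

\begin{proof}
Let $V=U(s)$, and let $\chi,\delta>0$ be small. We apply Proposition~\ref{prop:release} with $w=1$ to $U^k$, and to the time reversal of $U^{k'}$. We obtain a path $U_-$ from $U^k(s-h)$ to a state $V_-$, and a path $U_+$ from a state $V_+$ to $U^{k'}(s+h)$. Their loads are at most $B+\delta$. The states $V_\pm=(\rho_\pm,m_\pm)$ tend to $V$ strongly as $\delta\to0$.

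To remove the jump at $s$, put $q=(1-\chi)/\chi$ and
\[
Z_-=\Big(\tfrac14(\rho_-+\rho_+)+2q|\rho_--\rho_+|+b,\ 0\Big),\qquad Z_+=Z_-+q(V_--V_+),
\]
where $b=M/2-2q\|\rho_--\rho_+\|_1$. For fixed $\chi$ and small $\delta$ we have $b>0$. Both densities have mass $M$ and are at least $\frac14(\rho_-+\rho_+)$. By construction,
\[
(1-\chi)V_-+\chi Z_-=(1-\chi)V_++\chi Z_+ .
\]
The function $|m_--m_+|^2/(\rho_-+\rho_+)$ is dominated by $2|m_-|^2/\rho_-+2|m_+|^2/\rho_+$, and it tends to zero in measure as $\delta\to0$. By Vitali's theorem and the doubling property of $P$, both $Z_\pm$ tend strongly to $(\frac12(\rho_V+M),0)$. So for small $\delta$ their energies are bounded independently of $\chi$.

By Lemma~\ref{lem:bridge} there are paths $B_-$ from $U^k(s-h)$ to $Z_-$ and $B_+$ from $Z_+$ to $U^{k'}(s+h)$, with loads bounded independently of $\chi$. The paths $(1-\chi)U_\pm+\chi B_\pm$ match at $s$ and have the required endpoints. By Lemma~\ref{lem:mix} their loads are at most $B+\delta+C(h,B)\chi$. We choose $\chi$, then $\delta$.
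\end{proof}

\section{From subsolutions to weak solutions}

From now on $\alpha\ge0$.

\begin{proposition}\label{prop:real}
Let $U$ be a subsolution on $[t_0,\tau]$ that is a path on $[t,\tau]$ for every $t>t_0$. Assume $\Lambda\le E-g$, where $g$ is positive and nondecreasing on $(t_0,\tau]$. For every $t_1\in(t_0,\tau)$ there is a weak solution of \eqref{eq:1}--\eqref{eq:2} on $[t_0,t_1]$ that starts from $U(t_0)$ and satisfies $\cE+2\alpha\int_{t_0}^t\cK\le E$. If $\alpha=0$, we can have equality on $(t_0,t_1]$.
\end{proposition}

\begin{proof}
We may assume that $g$ is continuous. Fix $t_2\in(t_1,\tau)$. Let $\bar g\le\tau-t_2$ be a positive nondecreasing function on $(t_0,\tau]$, to be chosen. Take $\ell$ smooth on $(t_0,\tau]$ with
\[
\ell(t_0)=\dot\ell(t_0)=0,\qquad\ddot\ell>0,\qquad\ell+\dot\ell+\ddot\ell\le\bar g .
\]

\step{Step 1: Smoothing.} Let $Y$ be a standard Gaussian vector and $\sigma$ an independent random variable with a density in $C_c^\infty(0,1)$. Put $\vartheta=t+\sigma\ell(t)$, $\xi=\ell(t)Y$ and $S=\bS(U)+R$. Define
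\[
\rho^\sharp=\rho,\qquad m^\sharp=\dot\vartheta m+\dot\xi\rho,\qquad S^\sharp=\dot\vartheta^2S+\dot\vartheta(m\otimes\dot\xi+\dot\xi\otimes m)+\rho\,\dot\xi\otimes\dot\xi,
\]
where all right-hand sides are evaluated at $(\vartheta,x-\xi)$. With the same convention, the chain rule gives $\p_t\rho^\sharp+\DIV m^\sharp=0$ and
\[
\p_tm^\sharp+\DIV S^\sharp=-\dot\vartheta^2(\alpha m+\rho\nabla W*\rho)+\ddot\vartheta m+\ddot\xi\rho .
\]
Since $\dot\vartheta\ge1$, we have $S^\sharp-\bS(U^\sharp)=\dot\vartheta^2R+(\dot\vartheta^2-1)p(\rho)I\ge0$.

The averages $\tilde U=\bE U^\sharp$ and $\tilde S=\bE S^\sharp$ are smooth on $(t_0,t_2)\times\Td$. They satisfy $\tilde\rho>0$, $\int\tilde m=0$ and $\tilde S\ge\bS(\tilde U)$. Also $\tilde U(t)\rightharpoonup U(t_0)$ as $t\downarrow t_0$. The functions $W*\rho$ and $\nabla W*\rho$ are Lipschitz in $(t,x)$, by \eqref{eq:1}. Hence
\[
\p_t\tilde m+\DIV\tilde S=-\alpha\tilde m-\tilde\rho\nabla W*\tilde\rho+f,\qquad\int f=0,\quad\|f(t)\|_1\le C\bar g(t).
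\]
So $\tilde U$ solves \eqref{eq:sub} with the continuous, positive definite stress
\[
\tilde R=\tilde S-\bS(\tilde U)+\cA(-f)+\ell I .
\]

\step{Step 2: The energy.} We have $\Phi=\frac12\tr S(\Td)-\frac d2\int p(\rho)$. Therefore
\[
\tilde\Phi(t)\le\bE\Phi(\vartheta)+C\bar g(t)+\frac d2\Big(\bE\int p(\rho^\sharp)-\int p(\tilde\rho)\Big).
\]
Since $U$ is strongly continuous on $(t_0,\tau]$, the last bracket tends to zero with $\ell$, locally uniformly in $t>t_0$. So for any $\delta>0$ we can choose $\bar g$ such that the last two terms add up to at most $\delta g(t)$. By Jensen's inequality,
\[
\int P(\tilde\rho)+\cI(\tilde\rho)\le\bE\Big[\int P(\rho)+\cI(\rho)\Big](\vartheta)+C\bar g(t).
\]
Finally, $\int_{t_0}^t\Phi(\vartheta)\le\int_{t_0}^{\vartheta(t)}\Phi$ because $\dot\vartheta\ge1$. Altogether $\tilde\Lambda(t)\le\bE\Lambda(\vartheta)+C\delta g(t)<E$ for small $\delta$. If $\alpha=0$, we add a positive, time-dependent multiple of $I$ to $\tilde R$ so that $\tilde\Lambda\equiv E$.

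\step{Step 3: Convex integration.} We apply Proposition~\ref{prop:nash} on $(t_0,t_2)$. It gives $m'$ such that $(\tilde\rho,m')$ solves \eqref{eq:1}--\eqref{eq:2}, has kinetic energy $\tilde\Phi(t)$ for every $t$, and converges weakly to $U(t_0)$ as $t\downarrow t_0$. For this solution $\cE+2\alpha\int_{t_0}^t\cK=\tilde\Lambda$.
\end{proof}

\begin{rem}\label{rem:eps}
Propositions~\ref{prop:approx} and~\ref{prop:real} use only \eqref{eq:A}, not \eqref{eq:H} or $p'(0)>0$. Applying them on successive intervals gives a global weak solution that satisfies \eqref{eq:EI} with $\cE(U^0)+\eps$ on the right-hand side, for any prescribed $\eps>0$. This holds for all $\gamma\ge1$, and for \eqref{eq:EK} with $F=\rho^2(1-\rho)^2$ and small $\eta$. The purpose of \eqref{eq:H} is to reach $\eps=0$.
\end{rem}

\section{Existence of dissipative weak solutions}

Let $E_0=\cE(U^0)$, and take $\tau$, $\kappa$, $C_0$ from Proposition~\ref{prop:track} with $E^*=E_0+1$. An \emph{approximating sequence} is a sequence of paths $U^k$ on $[0,\tau]$ with $\Lambda^k\le E_0+1$ such that $U^k\to U$ in $\|\cdot\|_w$ and $z^k\to z$, both uniformly in time. By the Arzel\`a-Ascoli theorem, any sequence of paths with this bound has such a subsequence. We write
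\[
\Delta(t)=E_0-z(t)-\cE(U(t)),\qquad\Lambda^\infty(a,b)=\limsup_{k\to\infty}\,\esssup_{(a,b)}\Lambda^k .
\]
The next lemma turns a part of the defect $\Delta$ into a reserve and hardly changes $\Delta$ at later times.

\begin{lem}\label{lem:harvest}
Let $0\le a<b\le\tau$, $g\ge0$, $G>0$, $0<c_0\le1/C_0(G)$ and $0<\eps\le\frac12$. Consider an approximating sequence with $\Lambda^\infty(a,\tau)\le E_0-g$ and with $\Delta>G$ on a subset of $(a,b)$ of positive measure. Then there are $s\in(a,b)$ and an approximating sequence $\hat U^k$, equal on $[0,a]$ to a subsequence of $U^k$, such that
\[
\hat\Lambda^\infty(a,s)\le E_0-g+\eps,\qquad\hat\Lambda^\infty(s,\tau)\le E_0-\tfrac\kappa2c_0G,
\]
and $\hat\Delta\ge\Delta-C_2\,C_0(G)c_0$ on $(s,\tau)$. The constant $C_2$ depends only on $E^*$ and on the system.
\end{lem}

\begin{proof}
Choose a regular time $s\in(a,b)$ with $\Delta(s)>G$, and a small $\delta<s-a$. For large $k$ we have $L^k\le E_0-g-z(s)+C\delta$ on $[s-\delta,s]$. We replace $U^k$ on this interval by the path of Proposition~\ref{prop:release} with $w=c_0$ and tolerance $\delta$. The frictional loss on the interval is $O(\delta)$. So $\hat\Lambda^k\le E_0-g+C\delta$ on $(a,s)$, and $|\hat z^k(s)-z(s)|\le C\delta$.

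For large $k$, the restriction of $U^k$ to $[s,\tau]$ satisfies the hypothesis of Proposition~\ref{prop:track} with $E=E_0-z(s)+\delta$. Moreover,
\[
\cE(V^k)\le\cE(U(s))+\delta<E-G,
\]
and $\|\rho_{V^k}-\rho^k(s)\|_*$ is as small as we wish for small $\delta$ and large $k$. We continue by Proposition~\ref{prop:track} with $V'=V^k$ and $G_0=G$. On $(s,\tau)$ this gives
\[
\hat\Lambda^k\le E_0-\kappa c_0G+C\delta,\qquad\hat z^k\le z^k+C_0c_0+C\delta .
\]
Pass to a convergent subsequence. For each $t>s$ its limit has the form $\hat U(t)=(1-c)U(t)+cU'$ with $c\le C_0c_0$ and $\cE(U')\le E^*$. So $\cE(\hat U(t))\le\cE(U(t))+Cc$ by \eqref{eq:Emix}. Taking $\delta$ small concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to construct the solution on $[0,\tau/2]$. Indeed, the energy at later times is at most $E_0$, so the construction can be repeated with the same $\tau$. If $\alpha=0$, we restart at a time in $[\tau/4,\tau/2]$ at which the energy equals $E_0$.

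\step{Step 1: The time of first defect.} Proposition~\ref{prop:approx} gives an approximating sequence with $U^k(0)=U^0$, $r^k\to0$ and $\Lambda^\infty(0,\tau)\le E_0$. By lower semicontinuity, $\Delta\ge0$. Let $t_0\in[0,\tau]$ be the largest time such that $\Delta=0$ a.e.\ on $(0,t_0)$. For a.e.\ $t<t_0$ we have $\limsup_k\cE(U^k(t))\le\cE(U(t))$, so $U^k(t)\to U(t)$ strongly. Hence $U$ is a weak solution on $[0,t_0]$, and $z=2\alpha\int_0^t\cK(U)$ there. So \eqref{eq:EI} holds on $[0,t_0]$, with equality for a.e.\ $t$. If $t_0\ge\tau/2$, we are done. We assume from now on that $t_0<\tau/2$.

\step{Step 2: Approximations with a uniform reserve.} By the choice of $t_0$, there are times $\tau=b_1>b_2>\dots\downarrow t_0$ and numbers $G_1\ge G_2\ge\dots>0$ such that $\Delta>2G_j$ on a subset of $(b_{j+1},b_j)$ of positive measure. Choose $c_1\ge c_2\ge\dots>0$ with $c_j\le1/C_0(G_j)$ and
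\begin{equation}\label{eq:cj}
\sum_{i>j}C_2\,C_0(G_i)c_i\le G_j\qquad\text{for all }j .
\end{equation}
Put $g_j=\frac\kappa8c_jG_j$. This sequence is nonincreasing, and we may assume $g_1\le\frac12$.

Fix $n$. We apply Lemma~\ref{lem:harvest} successively for $j=n,n-1,\dots,1$, with $(a,b)=(b_{j+1},b_j)$, $G=G_j$ and $c_0=c_j$. For $j=n$ we take $g=0$ and $\eps=\frac12$. For $j<n$ we take $g=4g_{j+1}$, which is provided by the previous application, and $\eps=g_{j+1}$. By \eqref{eq:cj}, the earlier applications have lowered $\Delta$ on $(b_{j+1},b_j)$ by at most $G_j$. So the hypothesis on $\Delta$ holds each time.

From the final sequence we select one member $\bar U^n$ with a large index. It coincides on $[0,t_0]$ with some $U^k$, $k\ge n$, and
\begin{equation}\label{eq:res}
\bar\Lambda^n\le E_0-2g_{j+1}\qquad\text{on }(b_{j+1},b_j),\quad\text{for all }j<n .
\end{equation}
The reserve $g_{j+1}$ does not depend on $n$. Along a subsequence, $\bar U^n\to\bar U$ and $\bar z^n\to\bar z$ uniformly, with $\bar U(t_0)=U(t_0)$ and $\bar z(t_0)=z(t_0)$.

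\step{Step 3: One subsolution with a positive reserve.} We cannot use $\bar U$ itself, because passing to the weak limit may raise the load. Instead we glue the paths $\bar U^n$ together. Let $\eps_j=\eps\,2^{-j}g_{j+2}$, with $\eps$ small. For $j\ge2$ choose a time $s_j$ that is regular for $\bar U$, and $0<h_j\le\eps_j$, such that
\[
I_j=[s_j-h_j,s_j+h_j]\subset(b_{j+1},b_j).
\]
By \eqref{eq:res}, for large $n$,
\[
\bar L^n\le E_0-2g_{j+1}-\bar z(s_j)+C\eps_j\qquad\text{on }I_j .
\]
Choose indices $n_j\ge j+2$, $j\ge1$, so large that $\|\bar z^{n_j}-\bar z\|_\infty\le\eps_j$ and that, for each $j\ge2$, Proposition~\ref{prop:glue} applies on $I_j$ to the pair $n_j,n_{j-1}$ with tolerance $\eps_j$.

Define $U^*$ as $\bar U^{n_j}$ between $I_{j+1}$ and $I_j$, as $\bar U^{n_1}$ to the right of $I_2$, and as the path of Proposition~\ref{prop:glue} on each $I_j$. It is a path on $[t,\tau]$ for every $t>t_0$. Its load is bounded, and $U^*(t)\rightharpoonup U(t_0)$ as $t\downarrow t_0$. So it is a subsolution on $[t_0,\tau]$.

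On $I_j$, and on the interval where $U^*=\bar U^{n_j}$, the increments of $z^*$ and $\bar z$ differ by at most $C\eps_j$. Let $t$ lie in $I_{j+1}$ or in the adjacent interval where $U^*=\bar U^{n_j}$. Counting friction from $t_0$, we obtain
\[
\Lambda^*(t)\le E_0-z(t_0)-2g_{j+2}+C\sum_{i\ge j}\eps_i\le E_0-z(t_0)-g_{j+2}
\]
if $\eps$ is small.

\step{Step 4: Conclusion.} We apply Proposition~\ref{prop:real} to $U^*$ with $E=E_0-z(t_0)$ and $t_1=\tau/2$. It continues $U|_{[0,t_0]}$ to a weak solution on $[0,\tau/2]$ that satisfies \eqref{eq:EI}. If $\alpha=0$, equality holds for a.e.\ $t$.
\end{proof}

\appendix

\section{Inequalities for the Jensen gap}\label{app:ineq}

Put $a_s=a+s(b-a)$. Taylor's formula gives
\[
J_cf(a,b)=(b-a)^2\int_0^1\min\{s(1-c),c(1-s)\}\,f''(a_s)\,ds .
\]
Since $J_\beta P(b,a)=J_{1-\beta}P(a,b)$, it follows that
\begin{equation}\label{eq:taylor}
\frac{J_cf(a,b)}{(b-a)^2}\le c\int_0^1(1-s)\,f''(a_s)_+\,ds,\qquad\frac{Q(a,b)}{(b-a)^2}\ge\int_0^{1-\beta}s\,P''(a_s)\,ds .
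\end{equation}

\begin{proof}[Verification of Example~\ref{ex}]
(1) The term $a_0\rho$ does not change $J_cp$, decreases $J_c(\frac d2p-P)$ and increases $Q$. So it suffices to treat $p=\rho^\gamma$. Then $p=(\gamma-1)P$ and $\frac d2p-P=(K-1)P$.

The function $a_s/s$ is nonincreasing and $a_s/(1-s)$ is nondecreasing. By Chebyshev's integral inequality, the mean of $s$ for the weight $a_s^{\gamma-2}$ lies between its means for the weights $(1-s)^{\gamma-2}$ and $s^{\gamma-2}$. These means are $1/\gamma$ and $(\gamma-1)/\gamma$. Thus
\[
\int_0^1s\,a_s^{\gamma-2}ds\ge\min\Big\{\gamma-1,\frac1{\gamma-1}\Big\}\int_0^1(1-s)\,a_s^{\gamma-2}ds .
\]
By homogeneity we may take $a+b=1$, and then $\min\{s,1-s\}\le a_s\le1$. So cutting the left integral at $1-\beta$ changes it by a relative amount that tends to zero with $\beta$, uniformly in $a,b$. By \eqref{eq:taylor}, condition \eqref{eq:H} holds for small $\beta$ whenever
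\[
\tfrac d2(\gamma-1)-1<\min\Big\{\gamma-1,\frac1{\gamma-1}\Big\}.
\]
This inequality is equivalent to $\gamma<\gamma_d$.

(2) Let $b_0=\sup(|F_0''|+\rho|F_0'''|)$. Then $p'(0)=a_0$, $P''\ge\eta^{-2}-b_0$ and $|p''-\eta^{-2}|\le b_0$. For $d\le3$ and $7b_0\eta^2<1$,
\[
\tfrac d2p''-P''\le\tfrac12\eta^{-2}+\tfrac52b_0<\eta^{-2}-b_0 .
\]
Again \eqref{eq:H} follows from \eqref{eq:taylor} for small $\beta$.
\end{proof}

\begin{lem}\label{lem:L1}
If $p'(0)>0$ and $U,U'$ are states with energy at most $E^*$, then
\[
\|\rho'-\rho\|_1^2+\|m'-m\|_1^2\le C\,\cV(U,U').
\]
\end{lem}

\begin{proof}
Let $\rho_-=\min\{\rho,\rho'\}$ and $\rho_+=\max\{\rho,\rho'\}$. Let $u,u'$ be the velocities, and let $u_+$ be the velocity of the denser state at each point. We have $P''(a)\ge p'(0)/a$ and
\[
J_\beta\cK(U',U)=\frac12\int\frac{\beta(1-\beta)\rho\rho'}{\beta\rho+(1-\beta)\rho'}\,|u-u'|^2 .
\]
Together with \eqref{eq:taylor}, this gives
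\[
\int\frac{(\rho'-\rho)^2}{\rho_+}+\int\rho_-|u-u'|^2\le C\cV .
\]
Now use $|m'-m|\le\rho_-|u-u'|+|\rho'-\rho||u_+|$, the bounds $\int\rho_+\le2M$ and $\int\rho_+|u_+|^2\le4E^*$, and the Cauchy-Schwarz inequality.
\end{proof}

\section{Convex integration with a prescribed density}

Results of this kind are known, see \cite{DFM,CVY}. We include a proof of the version we need, which has friction and prescribes the kinetic energy at every time. For a given $\rho$ write $\mathcal L(m)=\p_tm+\alpha m+\DIV(m\otimes m/\rho)$.

\begin{proposition}\label{prop:nash}
Let $\rho>0$ and $m$ be smooth, and let $R$ be continuous and positive definite, on $(t_0,t_2)\times\Td$. Then there is $m'\in C((t_0,t_2);L^2)$ such that $\DIV m'=\DIV m$, $\mathcal L(m')=\mathcal L(m)+\DIV R$ and, for every $t$,
\[
\int\frac{|m'|^2}\rho=\int\Big(\frac{|m|^2}\rho+\tr R\Big),\qquad\|m'-m\|_{H^{-1}}\le t-t_0 .
\]
\end{proposition}

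\begin{proof}
Call two pairs $(m,R)$ \emph{equivalent} if they have the same $\DIV m$, the same $\mathcal L(m)+\DIV R$, and the same $\int(|m|^2/\rho+\tr R)$ at each time.

\step{Step 1: One direction.} Let $g$ be smooth with compact support in time, $a\in\Z^d\setminus\{0\}$ and $\delta>0$. We claim that $(m,R)$ is equivalent to $(m+w,\,R-g^2a\otimes a+E)$ for some smooth $w,E$, supported in the time support of $g$, with $\|E\|_\infty+\sup_t\|w\|_{H^{-1}}\le\delta$.

Since $d\ge2$, there is $\nu\in\Z^d\setminus\{0\}$ orthogonal to $a$. Take a finite smooth partition $\sum_{j\ge1}\chi_j^2=1$ on the support of $g$, with overlap bounded in terms of $d$. We choose it so that $u=m/\rho$ is within $\delta'$ of a constant $u_j$ on the support of $\chi_j$. For $\lambda\in\mathbb N$ put $\phi_j=2\pi j\,\nu\cdot(x-tu_j)$, $b_j=\sqrt{2\rho}\,g\chi_j$ and
\[
w=\DIV\sum_j\frac{b_j\sin(\lambda\phi_j)}{2\pi j\lambda|\nu|^2}\,(a\otimes\nu-\nu\otimes a).
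\]
Then $\DIV w=0$ and $w=w_p+O(1/\lambda)$, where $w_p=\sum_jw_j$ and $w_j=b_j\cos(\lambda\phi_j)\,a$. We have
\[
\mathcal L(m+w)-\mathcal L(m)=\DIV(g^2a\otimes a+E_1)+f,
\]
where $|E_1|\le C\delta'+O(1/\lambda)$ with $C$ independent of $\delta'$, and
\[
f=\p_tw+\alpha w+\DIV\Big(\sum_j(u_j\otimes w_j+w_j\otimes u_j)+\frac{w_p\otimes w_p}{\rho}-g^2a\otimes a\Big).
\]
The terms of order $\lambda$ in $f$ cancel, because $(\p_t+u_j\cdot\nabla)\phi_j=0$ and $a\cdot\nu=0$. Every remaining term oscillates with a nonzero spatial frequency in $\lambda\Z\nu$. So $f$ is bounded, has zero mean, and tends to zero weakly in $x$, uniformly in $t$, as $\lambda\to\infty$.

With $v=\Delta^{-1}f$, the symmetric field $E_2=\nabla v+\nabla v^T-(\DIV v)I$ satisfies $\DIV E_2=f$. It tends to zero uniformly, because $f\mapsto E_2$ is a convolution with an integrable kernel. Moreover, $\int(|m+w|^2-|m|^2)/\rho\to\int g^2|a|^2$ uniformly in $t$. We take $E=-E_1-E_2+e(t)I$, where the small function $e$ restores the energy identity. Choosing $\delta'$ and then $\lambda$ proves the claim.

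\step{Step 2: Halving the stress.} Let $J\subset(t_0,t_2)$ be compact, and let $\zeta\in C_c^\infty((t_0,t_2);[0,1])$ equal $1$ on $J$. Positive combinations of the matrices $a\otimes a$, $a\in\Z^d$, are dense in the positive semidefinite cone. By a partition of unity, $\frac34\zeta^2R$ is therefore a uniform limit of finite sums $\sum_ig_i^2a_i\otimes a_i$ with smooth $g_i$ supported where $\zeta$ is. We remove these terms one after another by Step 1. This gives an equivalent pair $(\hat m,\hat R)$ with $\hat R>0$ everywhere and $\tr\hat R\le\frac12\tr R$ on $J$. The difference $\hat m-m$ has compact support in time and is as small as we wish in $L^\infty_tH^{-1}$.

\step{Step 3: Iteration.} Apply Step 2 with compact intervals $J_n\uparrow(t_0,t_2)$. We obtain equivalent pairs $(m_n,R_n)$, with $m_1=m$ and $R_n\to0$ locally uniformly. We may require $\|m_{n+1}-m_n\|_{H^{-1}}\le2^{-n}(t-t_0)$ and
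\[
\Big|\int(m_{n+1}-m_n)\cdot\frac{m_k}\rho\Big|\le2^{-n}\qquad\text{for }t\in J_k,\ k\le n .
\]
For $t\in J_k$ and $n>k$, equivalence then yields
\[
\int\frac{|m_n-m_k|^2}\rho=\int(\tr R_k-\tr R_n)-2\int(m_n-m_k)\cdot\frac{m_k}\rho\le\int\tr R_k+2^{2-k}.
\]
So $m_n$ converges in $L^2$, locally uniformly in time, and its limit has all the required properties.
\end{proof}

\end{document}
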